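\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\K}{\mathcal K}
\newcommand{\Fin}{\mathcal F}
\newcommand{\Lin}{\mathcal L}
\newcommand{\T}{\mathcal T}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathfrak X}
\newcommand{\NA}{\operatorname{NA}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Norm-attaining operators on additive renormings of $c_0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Z$ be $c_0$ normed by the supremum norm plus any uniformly convergent series of finite-rank seminorms, or a compact Hilbertian smoothing of such a space. We prove that norm-attaining finite-rank operators are dense in $\K(Z,F)$ for every Banach space $F$. Han, Mart\'in and Rodr\'iguez-Vidanes obtained this for Read's space and its smoothing. We prove it also for Mart\'in's space $\X$, which solves the density problem they left open. The result does not extend to compact seminorms: for every positive sequence $(\lambda_n)$, adding a suitable seminorm $s(x)\le\sum\lambda_n|x_n|$ destroys the density, already for $F=\ell_2^3$.
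\end{abstract}

\maketitle

\section{Introduction}

We work over the real field. Given Banach spaces $Z$ and $F$, the symbols $\Lin(Z,F)$, $\K(Z,F)$ and $\Fin(Z,F)$ stand for the bounded, the compact and the finite-rank operators, and $\NA(Z,F)$ for the operators $T$ with $\|Tx\|=\|T\|$ at some unit vector $x$. We say that $Z$ has \emph{property (D)} if
$$
\overline{\NA(Z,F)\cap\Fin(Z,F)}=\K(Z,F)\quad\text{for every Banach space }F.
$$

For scalar-valued operators, density is the Bishop--Phelps theorem \cite{BP}. It can fail for bounded operators, as Lindenstrauss \cite{Lin} showed, and for compact ones, as Mart\'in \cite{MarC} showed. The question for finite-dimensional ranges, that is, whether these have Lindenstrauss' property B, goes back to Johnson and Wolfe \cite{JW}. The usual sufficient conditions for (D) require large linear subspaces of norm-attaining functionals \cite{JW,KLMW2}. Natural test cases are therefore the renormings of $c_0$ in which those functionals contain no plane: Read's space $\mathcal R$ \cite{Read,Rmo}, its smoothing $\widetilde{\mathcal R}$ \cite{KLM}, the norms of Kadets, L\'opez-P\'erez, Mart\'in and Werner \cite[Theorem~3.1]{KLMW1}, and Mart\'in's space $\X$ \cite{Mar}.

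The closest earlier work is that of Han, Mart\'in and Rodr\'iguez-Vidanes, who proved that $\mathcal R$ and $\widetilde{\mathcal R}$ have (D) \cite[Theorem~3.5 and Corollary~4.4]{HMR}. Read's norm has the form $\|x\|_\infty+\sum r_n|v_n(x)|$ with finitely supported $v_n$. Its partial sums thus admit contractive coordinate projections, on which their proof depends. For $\X$ they produced norm-attaining operators of every finite rank and left the density open \cite[Subsection~6.3]{HMR}.

We first remove all assumptions on the summands other than finite rank: every norm
$$
\|x\|_\infty+\sum_{m=1}^\infty s_m(x),\qquad s_m\text{ a seminorm of finite rank},
$$
with the series converging uniformly on the unit ball, has (D), and so do its smoothings (Theorem~\ref{thm:finite}). This covers $\mathcal R$, $\widetilde{\mathcal R}$ and the norms that \cite[Theorem~3.1]{KLMW1} builds from the supremum norm. The seminorms need no regularity. The proof finds one functional on $F$ that serves a set of vertices of the cube of positive measure, and then examines the edges between these vertices.

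Mart\'in's norm has a different shape, since its summands have infinite rank and are added after the smoothing. By a second-order analysis we show that $\X$ has (D) as well (Theorem~\ref{thm:martin}). In both theorems, $\NA(Z,F)$ is consequently dense in $\Lin(Z,F)$ whenever $F$ contains no copy of $c_0$, because all operators are then compact \cite[Section~2.4]{AK}.

These results suggest that adding an arbitrary compact seminorm to the supremum norm, or to a smoothing of it, might preserve (D). We disprove this, and show that no rate of decay of the seminorm is sufficient (Theorem~\ref{thm:counter}). The range is $\ell_2^3$, which thus fails property B. What matters here is how close the domain is to those of the positive theorems. We do not decide the case of general finite-rank seminorms added after the smoothing.

Several ingredients are borrowed. Lemma~\ref{lem:V} is an affine version of \cite[Lemma~3.1 and Theorem~3.2]{HMR}, and moving the contact point on a Hilbert ball also occurs in \cite[Section~4]{HMR}. The measure estimate in Lemma~\ref{lem:common} is in the spirit of Alexandrov's maximum principle. Lemma~\ref{lem:bumps} uses the classical example showing that the Laplacian does not control the Hessian in the uniform norm (compare \cite{LM}).

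Section~\ref{sec:prelim} fixes notation and reduces (D) to a variational statement. Sections~\ref{sec:finite}, \ref{sec:martin} and \ref{sec:compact} deal with finite-rank seminorms, Mart\'in's space and compact seminorms, and are independent of each other.

\section{Preliminaries}\label{sec:prelim}

This section collects notation, the features of $\X$ that we use, and the criterion behind both density theorems.

\subsection{Notation}
The unit ball of a norm $q$ is $B_q$. Hilbert norms are written $|\cdot|$, and $P_L$ truncates a sequence to its first $L$ coordinates. A continuous seminorm has \emph{finite rank} if its kernel has finite codimension. For a convex function $u$ with a chosen subgradient $u'(x)\in\partial u(x)$, put
$$
D_u(x;h):=u(x+h)-u(x)-u'(x)h\ge0.
$$

A \emph{smoothing} of a norm $q$ on $X$ is a norm with unit ball $B_q+U(B_G)$, where $G$ is a Hilbert space and $U:G\to X$ is compact with dense range \cite{DGS}. We use \cite[Theorem~4.3]{HMR}: if $\NA((X,q),F)$ is dense for all finite-dimensional $F$, then the same holds for every smoothing of $q$. Since $\ell_1$ has the approximation property, it is enough to verify (D) for finite-dimensional $F$ when $Z$ is isomorphic to $c_0$.

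\subsection{Mart\'in's space}
The following is taken from \cite[Lemma~A and the proof of Theorem~1]{Mar}.
\begin{enumerate}
\item[(M1)] The base norm $q$ is the one provided by \cite[Lemma~11]{KLM}, namely a smoothing of $\|\cdot\|_\infty$.
\item[(M2)] For a positive sequence $\Phi\in\ell_1$, let $\nu_\Phi$ be the norm on $\ell_1$ with unit ball $B_{\ell_1}+\Phi B_{\ell_2}$, the product being coordinatewise. It is smooth, with dual norm $\|w\|_\infty+|\Phi w|$.
\item[(M3)] The norm of $\X$ is $q+\sum_m\nu_{\Phi_m}\circ R_m$, where $(R_mx)_n=m2^{-m-n}v^*_{n,m}(x)$. The $v^*_{n,m}\in\ell_1$ are the images of the unit vectors under a bounded injective operator on $\ell_1(\N\times\N)$. For each $m$, their normalizations are dense in the dual sphere.
\end{enumerate}
In particular, $R_m$ is injective on $\ell_\infty$, and $R_m(c_0)$ is dense in $\ell_1$ because $R_m^*$ is injective.

\subsection{A variational criterion}
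Let $q$ be an equivalent norm and $s$ a continuous seminorm on $c_0$. We say that $(q,s)$ has \emph{property (V)} if the following holds for every finite-dimensional $F$, every $T\in\Lin(c_0,F)$ and every $\eps>0$. There are continuous affine maps $\Lambda:c_0\to F$, $\ell:c_0\to\R$ and a number $\mu$, with $\|\Lambda y-Ty\|,|\ell(y)|,|\mu-1|\le\eps$ on $B_q$, such that
$$
\|\Lambda y\|+\ell(y)-\mu s(y)
$$
attains its maximum on $B_q$.

\begin{lemma}\label{lem:V}
\textup{(a)} If $(q,s)$ has \textup{(V)}, then $(c_0,q+s)$ has \textup{(D)}.

\textup{(b)} Let $s=\sum s_m$ be a series of seminorms converging uniformly on $B_q$. If every pair $(q,s_1+\dots+s_m)$ has \textup{(V)}, then so does $(q,s)$.
\end{lemma}

\begin{proof}
(a) Let $F$ be finite-dimensional and let $T$ have norm one for $p=q+s$, so that $\sup_{y\in B_q}(\|Ty\|-s(y))=1$. Apply (V) with $\eps$ small. Write $\Lambda=T'+w$ with $T'$ linear, and drop the constant term of $\ell$. By symmetry of $B_q$, the norms of $T'-T$, $w$ and $\ell$ are at most $\eps$. Let the maximum $m=1+O(\eps)$ be attained at $x$, and let $\xi\in F^*$ be a norming functional for $\Lambda x$. Then $x$ maximizes the positively homogeneous function $\xi T'+\ell-\mu s$ on $B_q$ with positive value, so $q(x)=1$.

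Take functionals $|f|\le q$ and $|h|\le s$ with $f(x)=1$ and $h(x)=s(x)$. Put $A_0=T'+f\otimes w$, $g=\ell+\|w\|f$ and $m_1=m+\|w\|$. On $B_q$ we have $\|A_0y\|\le\|\Lambda y\|+(1-f(y))\|w\|$. Hence $\|A_0y\|+g(y)-\mu s(y)\le m_1$, with equality at $x$. By symmetry and homogeneity,
$$
\|A_0y\|+|g(y)|\le m_1q(y)+\mu s(y)\qquad(y\in c_0).
$$
Let $\gamma=\max\{m_1,\mu\}$ and
$$
A=A_0+\bigl(g+(\gamma-m_1)f+(\gamma-\mu)h\bigr)\otimes\frac{A_0x}{\|A_0x\|}.
$$
Then $\|Ay\|\le\gamma p(y)$ with equality at $x$, and $\|A-T\|=O(\eps)$.

(b) Let $x$ be a maximum point given by (V) for $s_1+\dots+s_m$. Let $h$ be a functional dominated by the remainder $s''$ of the series, with $h(x)=s''(x)$. Adding $\mu(h-s'')\le0$ keeps the maximum at $x$, and $h$ is small when $m$ is large.
\end{proof}

\section{Seminorms of finite rank}\label{sec:finite}

In this section we verify (V) for the supremum norm and any seminorm of finite rank, by induction on the rank.

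Let $\Delta=\{-1,1\}^\N$ carry the uniform product probability $\mathbb P$, and let $t^n$ be $t\in\Delta$ with its $n$th sign reversed. Approximation by functions of finitely many coordinates shows that
\begin{equation}\label{eq:flip}
\psi(t^n)-\psi(t)\to0\ \text{ in probability, for every Borel map }\psi:\Delta\to\R^d.
\end{equation}
Throughout the section $a_n\in\R^k$, $\sum|a_n|<\infty$, and $z(x)=\sum x_na_n$ for $x\in\ell_\infty$. An \emph{edge} of a set $\T\subseteq\Delta$ is a segment $[z(t),z(t^n)]$ with $t,t^n\in\T$.

\begin{lemma}\label{lem:edges}
Assume that every tail of $(a_n)$ spans $\R^k$. Let $\T\subseteq\Delta$ be a Borel set, and let $f:\R^k\to\R$ be convex, and affine on every edge of $\T$. Then $f$ is affine near $z(t)$ for almost every $t\in\T$.
\end{lemma}

\begin{proof}
Every sequence in a finite-dimensional space has a subsequence $(b_i)$ such that $Pb_i/|Pb_i|$ converges for \emph{every} linear map $P$ into $\R^k$, where $0/0=0$. Indeed, we may assume that $b_i/|b_i|\to b\ne0$. This handles all $P$ with $Pb\ne0$. The other maps factor through the quotient by $\R b$, and induction on the dimension applies. So we can choose indices $n(i,j)$, $1\le j\le k$, tending to infinity with $i$, such that $(a_{n(i,j)})_j$ is a basis for each $i$, and $(a_{n(i,j)})_i$ has this convergence property for each $j$.

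Let $c(t)$ be the centroid of $K(t)=\partial f(z(t))$, and let $P_t$ be the orthogonal projection onto the span of $K(t)-c(t)$. Let $r(t)\in(0,1]$ be the largest number such that $K(t)-c(t)$ contains the ball of radius $r(t)$ of that span. These are Borel functions. Put $d_n(t)=P_ta_n/|P_ta_n|$.

Suppose that $t,t^n\in\T$, say with $t_n=-1$. A subgradient $v$ at the midpoint of the edge lies in $K(t)\cap K(t^n)$. By monotonicity of $\partial f$, it maximizes $\ip{\cdot}{a_n}$ on $K(t)$ and minimizes it on $K(t^n)$. Therefore
$$
\ip{v-c(t)}{d_n(t)}\ge r(t)|d_n(t)|\quad\text{and}\quad\ip{v-c(t^n)}{d_n(t^n)}\le0 .
$$
Since the sets $K(t)$ are uniformly bounded,
$$
r(t)|d_n(t)|\le C\bigl(|c(t)-c(t^n)|+|d_n(t)-d_n(t^n)|\bigr).
$$
The same inequality holds if $t_n=1$.

Fix $j$ and let $n=n(i,j)\to\infty$. Then $d_n$ converges pointwise, so the right-hand side tends to zero in probability by \eqref{eq:flip}. Also $\mathbb P(t\in\T,\,t^n\notin\T)\to0$. Thus $d_n\to0$ almost everywhere on $\T$. As $|d_n|\in\{0,1\}$, for almost every $t\in\T$ the map $P_t$ annihilates a basis. That is, $f$ is differentiable at $z(t)$.

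Now choose disjoint sets $J_i$ of $2k$ indices, each indexing two bases, so far out that $\sum_i\sum_{n\in J_i}\mathbb P(t\in\T,\,t^n\notin\T)<\infty$. For some choice of signs on $J_i$, the vectors $-t_na_n$, $n\in J_i$, positively span $\R^k$: make a generic vector a strictly positive combination of the first signed basis, and its opposite one of the second. By the two Borel--Cantelli lemmas, for almost every $t\in\T$ there is an $i$ such that $t$ has these signs on $J_i$ and $t^n\in\T$ for all $n\in J_i$. The convex hull of the corresponding edges is a neighbourhood of $z(t)$. The function $f$ agrees with its tangent at $z(t)$ on these edges, and hence on their convex hull.
\end{proof}

For a finite convex function $u$ on $\R^d$, the Lebesgue measure of $\partial u(A)$ defines a locally finite Borel measure $\mu_u(A)$, the Monge--Amp\`ere measure. It satisfies $\mu_{u+v}\ge\mu_u+\mu_v$ \cite[Chapter~2]{Fig}.

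\begin{lemma}\label{lem:common}
Let $F$ be finite-dimensional and $\eps>0$. Let $H:F^*\times\Delta\to\R$ be continuous, with each $H_t=H(\cdot,t)$ convex and $\rho$-Lipschitz. Then there are $\xi_0\in B_{F^*}$, a closed set $\T\subseteq\Delta$ with $\mathbb P(\T)>0$, and vectors $w_t\in\eps B_F$, such that $\xi_0$ maximizes $H_t(\xi)+\xi(w_t)$ on $B_{F^*}$ for every $t\in\T$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the compact set of pairs $(\xi,t)$ such that $\xi$ maximizes $H_t+w$ on $B_{F^*}$ for some $w\in\eps B_F$. Let $\Gamma_t$ be its sections. Put $g=(\rho+\eps)\operatorname{dist}(\cdot,B_{F^*})$, and let $u$ be the largest convex minorant of $g-H_t$.

If $\xi\in\Gamma_t$ corresponds to $w$, then $\xi$ minimizes $g-H_t-w$ on all of $F^*$. Hence $u$ is finite, $u(\xi)+H_t(\xi)=g(\xi)$, and $w\in\partial u(\xi)$. Every $w\in\eps B_F$ occurs in this way. Since $u+H_t\le g$, we also have $\partial(u+H_t)(\xi)\subseteq\partial g(\xi)$. Consequently
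$$
0<\operatorname{vol}(\eps B_F)\le\mu_u(\Gamma_t)\le\mu_{u+H_t}(\Gamma_t)\le\mu_g(\Gamma_t).
$$
The measure $\mu_g$ does not depend on $t$. By Fubini's theorem, some set $\T=\{t:(\xi_0,t)\in\Gamma\}$ has positive probability.
\end{proof}

\begin{proposition}\label{prop:cube}
Let $E$ and $F$ be finite-dimensional and $Y\subset E$ compact and convex. Let $\sigma:E\times\R^k\to\R$ be convex and Lipschitz, and $\Lambda_0:E\times c_0\to F$ continuous and affine. For every $\eps>0$ there are continuous affine maps $\Lambda,\ell$ and a number $\mu$, with $\|\Lambda-\Lambda_0\|,|\ell|,|\mu-1|\le\eps$ on $Y\times B_{c_0}$, such that
$$
\|\Lambda(y,x)\|+\ell(y,x)-\mu\,\sigma(y,z(x))
$$
attains its maximum on $Y\times B_{c_0}$.
\end{proposition}

\begin{proof}
We use induction on $k$. Errors of size $O(\eps)$ suffice. Let $L$ be a Lipschitz constant of $\sigma$ in its last variable. Finitely many coordinates of $x$ may be regarded as part of $y$, which changes neither $L$ nor the ranges of the functions involved. After a small change of $\Lambda_0$, we may thus assume that it depends only on $y$ and that $L\sum|a_n|\le\eps$. This settles $k=0$. It also allows us to assume that every tail of $(a_n)$ spans $\R^k$.

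It is enough to attain the maximum on a face $\{x_j=t_j,\ j\in J\}$, where $t\in\Delta$ and $J$ is finite. Indeed, extend $\Lambda$ and $\ell$ from the face so that they do not depend on these coordinates, and add $\mu L\sum_{j\in J}|a_j|t_jx_j$ to $\ell$. Then replacing $x_j$ by $t_j$ never decreases the function.

Define
\begin{gather*}
S(\xi,z)=\max_{y\in Y}\,[\xi(\Lambda_0y)-\sigma(y,z)],\\
m(w,z)=\max_{y\in Y}\,[\|\Lambda_0y+w\|-\sigma(y,z)]=\max_{\xi\in B_{F^*}}[S(\xi,z)+\xi(w)].
\end{gather*}
The function $S$ is convex in $\xi$ and concave in $z$. Lemma~\ref{lem:common} gives $\xi_0$, $\T$ and $w_t$ with
\begin{equation}\label{eq:common}
m(w_t,z(t))=S(\xi_0,z(t))+\xi_0(w_t)\qquad(t\in\T).
\end{equation}

\emph{Case 1: $S(\xi_0,\cdot)$ is not affine on some edge $[z(t),z(t^n)]$ of $\T$.}
Parametrize this edge by $z_r=\sum_{j\ne n}t_ja_j+ra_n$. Let $w(r)$ be the affine function whose values at $r=\pm1$ are the corresponding vectors among $w_t,w_{t^n}$. Choose $\beta$ so that $M(r)=m(w(r),z_r)+\beta r$ satisfies $M(1)=M(-1)$. Then $|\beta|\le2\eps$.

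The function $M$ dominates $S(\xi_0,z_r)+\xi_0(w(r))+\beta r$, which is concave and not affine on $[-1,1]$. By \eqref{eq:common}, the two agree at $\pm1$. Hence $M(0)>M(\pm1)$, and we can fix $\delta\in(0,1)$ with
\begin{equation}\label{eq:gap}
\max\{M(r):1-\delta\le|r|\le1+\delta\}<M(0).
\end{equation}

Write $a_j=\alpha_ja_n+a_j'$ with $a_j'\perp a_n$, and take $N>n$ with $\sum_{j>N}|\alpha_j|\le\delta$. Apply the induction hypothesis to the set $Y\times[-1-\delta,1+\delta]$, the map $\Lambda_0y+w(r)$, the vectors $(a'_j)_{j>N}$ in $a_n^\perp$, and the function
$$
\sigma'(y,r,z')=\sigma\Bigl(y,\sum_{j\le N,\,j\ne n}t_ja_j+ra_n+z'\Bigr)-\beta r .
$$
If $N$ is large and the perturbation is small, \eqref{eq:gap} forces $|r|<1-\delta$ at the resulting maximum point. Substitute $r=x_n+\sum_{j>N}\alpha_jx_j$. This maps the face $\{x_j=t_j:j\le N,\ j\ne n\}$ into the new domain, and it turns $\sigma'+\beta r$ into $\sigma(y,z(x))$. Its image contains the maximum point. The composed function is therefore of the required form and attains its maximum on the face.

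\emph{Case 2: $S(\xi_0,\cdot)$ is affine on every edge of $\T$.}
By Lemma~\ref{lem:edges}, it is affine on a small simplex containing $z_0=z(t)$ in its interior, for some $t\in\T$. At each vertex choose a point of $Y$ realizing $S(\xi_0,\cdot)$, and let $y(z)$ be the affine interpolation of these points. By concavity, $y(z)$ realizes $S(\xi_0,z)$ throughout the simplex. Thus $\alpha(z)=\sigma(y(z),z)$ is affine. By \eqref{eq:common}, $y(z_0)$ realizes $m(w_t,z_0)$.

For $z$ near $z_0$, define $z^*$ by $(1-\eps)z+\eps z^*=z_0$. For $y\in Y$, put $\tilde y=(1-\eps)y+\eps y(z^*)\in Y$. Convexity of $\sigma$ gives
$$
\|\Lambda_0\tilde y+w_t\|-\eps\alpha(z^*)-(1-\eps)\sigma(y,z)\le\|\Lambda_0\tilde y+w_t\|-\sigma(\tilde y,z_0)\le m(w_t,z_0),
$$
with equality when $y=y(z)$. On the face $\{x_j=t_j:j\le N\}$ with $N$ large we may substitute $z=z(x)$. The left-hand side is then the required function.
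\end{proof}

\begin{theorem}\label{thm:finite}
Let $p=\|\cdot\|_\infty+\sum_ms_m$, where the $s_m$ are finite-rank seminorms on $c_0$ and the series converges uniformly on $B_{c_0}$. Then $(c_0,p)$ and all its smoothings have property \textup{(D)}.
\end{theorem}

\begin{proof}
A partial sum has the form $\sigma(z(x))$ for a norm $\sigma$ on some $\R^k$. Apply Proposition~\ref{prop:cube} with $Y=\{0\}$, then Lemma~\ref{lem:V}, and finally \cite[Theorem~4.3]{HMR}.
\end{proof}

\section{Mart\'in's space}\label{sec:martin}

In this section we isolate a second-order condition on a seminorm. We check it for the summands in (M3), and show that it implies (V) over every smoothing of the supremum norm.

\subsection{Tame seminorms}
For a positive sequence $\lambda\in\ell_1$, let $E_\lambda$ be $\ell_\infty$ with the norm $\|x\|_\lambda=\sum\lambda_n|x_n|$. Its dual consists of the sequences that are $O(\lambda_n)$, and $B_{\ell_\infty}$ is compact in $E_\lambda$. We call a seminorm $s$ on $\ell_\infty$ \emph{tame} if there are such a $\lambda$ and a convex Lipschitz function $\Theta$ on $E_\lambda$ with the following properties.
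\begin{enumerate}
\item[(T1)] On $E_\lambda$, the seminorm $s$ is continuous, and G\^ateaux differentiable off the origin. Each function $r\mapsto\Theta(rz)$ is differentiable at $r=1$.
\item[(T2)] Let $\Theta$ be G\^ateaux differentiable at $z\ne0$ and let $\eps>0$. Then there are $\rho>0$, $d\in\N$ and operators $M_x\in\Lin(E_\lambda,\ell_2^d)$, depending continuously on $x$ for $\|x-z\|_\lambda\le\rho$, such that for these $x$ and $\|h\|_\lambda\le\rho$,
\begin{gather*}
|M_xh|^2\le D_s(x;h),\\
D_s(z;h)\le(1+\eps)|M_zh|^2+\eps\|h\|_\lambda^2+\eps D_\Theta(z;h).
\end{gather*}
\end{enumerate}
These conditions persist when $\lambda$ is enlarged. Finite sums of tame seminorms are tame: add the functions $\Theta$ and take direct sums of the $M_x$, noting that a sum of convex functions is differentiable only where each summand is.

\begin{proposition}\label{prop:tame}
Let $Rx=(v_n(x))_n$ with $\sum\|v_n\|_1<\infty$. Assume that $R$ is injective on $\ell_\infty$ and has dense range in $\ell_1$. Then $s=\nu_\Phi\circ R$ is tame.
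\end{proposition}

\begin{proof}
\emph{Step 1: a formula for $\nu=\nu_\Phi$.}
For $a\in\ell_1\setminus\{0\}$, write $\nu'(a)=\omega/(1+\kappa)$, where $\|\omega\|_\infty=1$ and $\kappa=|\Phi\omega|$. Put $t=\nu(a)$, $u=\Phi\omega/\kappa$ and $\tau=t/\kappa$. The functional $\omega$ supports both summands of the ball, so
$$
a=m+t\Phi u,\qquad\|m\|_1=t,\qquad\omega_nm_n=|m_n|.
$$
Hence $|m_n|=(|a_n|-\tau\Phi_n^2)_+$, and $|\omega_n|<1$ exactly when $|a_n|<\tau\Phi_n^2$. Since $\nu'$ is norm-to-weak$^*$ continuous, $\kappa$, $\tau$, $u\in\ell_2$ and each $\omega_n$ depend continuously on $a$.

For $g\in\ell_1$ and $\eta\in\ell_\infty$, set
$$
t_g=t+\nu'(a)g,\quad \hat g=g-(\nu'(a)g)\Phi u,\quad E(\eta)=|\Phi(\omega+\eta)|-\kappa-\ip{u}{\Phi\eta}.
$$
By (M2), $\nu(a+g)$ is the maximum of $\ip{\omega+\eta}{a+g}/(1+|\Phi(\omega+\eta)|)$ over $\|\omega+\eta\|_\infty\le1$. Subtracting $t_g$ gives
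\begin{equation}\label{eq:formula}
D_\nu(a;g)=\max_{\|\omega+\eta\|_\infty\le1}\frac{\ip{\eta}{\hat g}-\sum|\eta_nm_n|-t_gE(\eta)}{1+|\Phi(\omega+\eta)|}.
\end{equation}
The maximum is attained at $\eta=\omega(a+g)-\omega(a)$. Multiplying $E(\eta)$ by $|\Phi(\omega+\eta)|+\kappa+\ip{u}{\Phi\eta}$ shows that
\begin{equation}\label{eq:Q}
t_gE(\eta)=(1+o(1))\,Q(\eta),\qquad Q(\eta):=\tfrac\tau2\bigl(|\Phi\eta|^2-\ip{u}{\Phi\eta}^2\bigr),
\end{equation}
as $\|g\|_1+|\Phi\eta|\to0$, locally uniformly in $a$.

\medskip
\emph{Step 2: the function $\Theta$.}
Choose $1\le K_n\to\infty$ with $\sum K_n^2\|v_n\|_1<\infty$, and then $\lambda$ with $\sum_nK_n^2|v_n(e_j)|=o(\lambda_j)$. Then $R:E_\lambda\to\ell_1$ is compact, so $s'$ is norm continuous off the origin. Define
$$
\theta_n(r)=\max_{|\alpha|\le K_n^2}\Bigl(\alpha r-\frac{\Phi_n^2\alpha^2}{2K_n}\Bigr),\qquad
A_n^\pm(a)=\sum_j\Bigl(|a_j|\mp\frac{\Phi_j^2}{\Phi_n^2}a_n\Bigr)_+ .
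$$
The $\theta_n$ are convex, differentiable and $K_n^2$-Lipschitz. The $A_n^\pm$ are continuous and sublinear. For sufficiently small $\gamma_n>0$, the function
$$
\Theta(x)=\sum_n\theta_n(v_n(x))+\sum_{n,\pm}\gamma_n\max\{A_n^\pm,\nu\}(Rx)
$$
is Lipschitz on $E_\lambda$, and (T1) holds.

Let $\Theta$ be differentiable at $z\ne0$, and from now on let $a=Rz$. We claim that
\begin{equation}\label{eq:noborder}
|a_n|\ne\tau\Phi_n^2\quad\text{for all }n.
\end{equation}
If $a_n=\pm\tau\Phi_n^2$, then $A_n^\pm(a)=\|m\|_1=\nu(a)$. Differentiability of the corresponding maximum and density of the range of $R$ give $\partial A_n^\pm(a)=\{\nu'(a)\}$. But $A_n^\pm$ does not increase in the direction $\pm e_n$, whereas $\nu'(a)(\pm e_n)>0$. This proves the claim.

\medskip
\emph{Step 3: verification of \textup{(T2)}.}
Fix a small $\delta>0$, an index $n_0$ with $m_{n_0}\ne0$, and a large $N\ge n_0$. Let $I=\{n\le N:|\omega_n|<1\}$. On $\R^I$ we have $Q(\eta)\ge\frac\tau2u_{n_0}^2|\Phi\eta|^2$. So
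$$
\max_{\eta\in\R^I}\bigl(\ip{\eta}{g}-Q(\eta)\bigr)=|Ag|^2
$$
for a linear function $A$ of $(g_n)_{n\in I}$. Define $M_xh=\sqrt{(1-\delta)/(1+\kappa)}\,A\hat g$, where $g=Rh$ and $\hat g$ is computed at the point $Rx$. This is continuous in $x$.

For $x$ near $z$, the numbers $|\omega_n(Rx)|$, $n\in I$, stay away from $1$. For small $h$ we may thus insert the $\eta\in\R^I$ realizing $|A\hat g|^2$ into \eqref{eq:formula} at $Rx$. By \eqref{eq:Q}, this gives $D_s(x;h)\ge|M_xh|^2$.

For the upper estimate at $z$, let $\eta=\omega(a+g)-\omega(a)$ with $g$ small. By \eqref{eq:noborder}, $\eta=\eta'+\eta''$ with $\eta'\in\R^I$ and $\eta''$ supported beyond $N$. Let $\upsilon=|u-P_Nu|$, so that $|\ip{u}{\Phi\eta''}|\le\upsilon|\Phi\eta''|$. Expanding $Q$ gives
$$
Q(\eta)\ge(1-\upsilon/u_{n_0}^2)\,Q(\eta')+\tfrac\tau2(1-\upsilon-\upsilon^2)|\Phi\eta''|^2 .
$$
For $N$ large and then $g$ small, it follows that
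\begin{gather}
t_gE(\eta)\ge(1-\delta)Q(\eta')+\tfrac\tau4|\Phi\eta''|^2,\label{eq:t1}\\
\ip{\eta''}{\hat g-g}\le\upsilon\|g\|_1|\Phi\eta''|\le\tfrac\tau8|\Phi\eta''|^2+\delta\|g\|_1^2.\label{eq:t2}
\end{gather}

For $n>N$, test the maximum defining $\theta_n(a_n+g_n)$ with $\alpha=\theta_n'(a_n)+\eta_n/\delta$. This is allowed when $N$ is large. Indeed, $|\eta_n|\le2$; if $|\omega_n|=1$ then $\eta_n\theta'_n(a_n)\le0$, and otherwise $|\theta_n'(a_n)|\le K_n\tau$. We obtain
\begin{align}
\delta D_{\theta_n}(a_n;g_n)&\ge\eta_ng_n-|\eta_n|(|a_n|-K_n\Phi_n^2)_+-\frac{\Phi_n^2\eta_n^2}{2K_n\delta}\notag\\
&\ge\eta_ng_n-|\eta_nm_n|-\tfrac\tau8\Phi_n^2\eta_n^2.\label{eq:t3}
\end{align}
By \eqref{eq:t1}--\eqref{eq:t3}, the numerator in \eqref{eq:formula} is at most
$$
(1-\delta)^{-1}|A\hat g|^2+\delta\|g\|_1^2+\delta D_\Theta(z;h).
$$
The denominator tends to $1+\kappa$ as $g\to0$. Since $\delta$ is arbitrary, (T2) follows.
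\end{proof}

\subsection{Density of norm-attaining operators}

\begin{proposition}\label{prop:smooth}
If $q$ is a smoothing of $\|\cdot\|_\infty$ and $s$ is tame, then $(q,s)$ has \textup{(V)}.
\end{proposition}

\begin{proof}
Write $B_q=B_{c_0}+U(B_G)$, and let $\widetilde B=B_{\ell_\infty}+U(B_G)$, a compact subset of $E_\lambda$. Fix $T$ and $\eps\in(0,1)$. We may assume that $T$ is onto $F$ and, enlarging $\lambda$, that $\|Tx\|\le\|x\|_\lambda$. We may also assume that $\sup_{B_q}(\|T\cdot\|-s)>0$, since otherwise the origin is a maximum point.

\medskip
\emph{Step 1: a maximum in the bidual.}
Let
$$
\Omega(x)=\gamma\Theta(x)+\gamma\|\lambda\|_1\sum_n\lambda_nx_n^2+K\sum_{n>N}\lambda_nx_n .
$$
Let $z=y+Ub$, with $y\in B_{\ell_\infty}$ and $b\in B_G$, maximize $\|T\cdot\|+\Omega-s$ on $\widetilde B$. Let $\xi$ be a norming functional for $Tz$. Choose a subgradient of $\Theta$ at $z$, let $\theta$ be the resulting subgradient of $\Omega$, and put $f=\xi T+\theta-s'(z)$.

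We fix $K$, in terms of the Lipschitz constants only, so that $f_n>0$ for $n>N$ whenever $\gamma\le1$. We then take $\gamma>0$ so small and $N$ so large that $\|\theta\|_1\le\eps$, $z\neq0$ and $f(z)=\|Tz\|-s(z)+\theta(z)>0$.

The functional $f$ attains its maximum over $\widetilde B$ at $z$. Hence $f_ny_n=|f_n|$, $|b|=1$ and $U^*f=\beta b$ with $\beta>0$. The set $I=\{n:|y_n|<1\}$ is finite; let $J$ be its complement. With $D(e)=\|Tz+e\|-\|Tz\|-\xi(e)$, maximality and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:contact}
D(Th)+\gamma D_\Theta(z;h)+\gamma\|h\|_\lambda^2\le D_s(z;h)-f(h)\qquad(z+h\in\widetilde B).
\end{equation}

\medskip
\emph{Step 2: local estimates.}
An element of $\ell_1$ vanishing on $U(b^\perp)$ is a multiple of $f$, because $U^*$ is injective. If it also vanishes at $z$, it is zero. For $c\in b^\perp$ with $|c|\le1$, put $r(c)=1-\sqrt{1-|c|^2}$ and $h_c=U(c-r(c)b)$. Then $z+h_c\in\widetilde B$ and $-f(h_c)=\beta r(c)$.

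Applying \eqref{eq:contact} to $h_{tc}$ with $t\to0$ shows that all subgradients of $\Theta$ at $z$ agree on $U(b^\perp)$. By (T1) they agree at $z$. So $\Theta$ is G\^ateaux differentiable at $z$, and we can use (T2) with $\min\{\eps,\gamma/2\}$. The remaining term $\frac\gamma2\|h\|_\lambda^2$ in \eqref{eq:contact} absorbs the change from $M_z$ to a nearby $M_x$. Thus, after decreasing $\rho$,
\begin{equation}\label{eq:local}
D(Th)\le(1+\eps)|M_xh|^2-f(h)\quad\text{if } z+h\in\widetilde B\text{ and }\|h\|_\lambda,\|x-z\|_\lambda\le\rho .
\end{equation}

Taking $h=h_c$ yields $D(TUc)=O(|c|^2)$ on $b^\perp$. The first remark of this step gives $F=\R Tz+TU(b^\perp)$. Also $D(tTz+e)=(1+t)D(e/(1+t))$ for $t>-1$, and $D(e)\le2\|e\|$. Hence $D(e)\le C\|e\|^2$ on $F$. By convexity,
\begin{equation}\label{eq:absorb}
D\bigl((1-\eps)(e+e')\bigr)\le(1-\eps)D(e)+C\|e'\|^2/\eps\qquad(e,e'\in F).
\end{equation}

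\medskip
\emph{Step 3: a point of $c_0$ and the perturbed operator.}
We shall choose $\rho_1>0$ small, then $\delta>0$ small, then $L\geq N$ large. The symbol $o(1)$ denotes quantities that become uniformly small under these choices. Put
$$
f^\delta=f+\delta\sum_{n\in J}\lambda_ny_ne_n,\qquad z^\delta=y+U\frac{U^*f^\delta}{|U^*f^\delta|},\qquad M=M_{z^\delta}.
$$
Let $\tilde f=P_Lf^\delta$, and write $U^*\tilde f=\tilde\beta\tilde b$ with $\tilde\beta>0$ and $|\tilde b|=1$. Set $x=P_Ly+U\tilde b\in B_q$. In $E_\lambda$ we have $x\to z^\delta$ as $L\to\infty$, and $z^\delta\to z$ as $\delta\to0$.

For $(k,c)\in\ell_\infty\times G$, define
$$
\pi(k,c)=k+Uc,\qquad\Xi(k,c)=\bigl(\sqrt{\beta/2}\,c,\ M\pi(k,c)\bigr)\in G\oplus\ell_2^d.
$$
Let $\mathcal H=\R^I\times b^\perp$. The subspace $\Xi(\mathcal H)$ is closed, since $I$ is finite and $\Xi$ is bounded below on $b^\perp$. Choose a linear map $B:\ell_2^d\to\mathcal H$ such that $\Xi B\zeta$ is the orthogonal projection of $(0,\zeta)$ onto $\Xi(\mathcal H)$. Expanding the square shows that, for $v\in\mathcal H$ and $k\in\ell_\infty$,
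\begin{equation}\label{eq:proj}
|\Xi(v+(k,0)+B\zeta)|^2\le|\Xi(v+(k,0))+(0,\zeta)|^2+2|\zeta|\,|Mk|.
\end{equation}

Define on $c_0$ the operators
$$
Z=M_x-MP_L,\qquad T'=(1-\eps)\,T(P_L+\pi BZ).
$$
The map $B$ does not depend on $L$. So $\|Z\|\to0$ and $T'\to(1-\eps)T$ as $L\to\infty$. We claim that
\begin{equation}\label{eq:claim}
D(T'h)\le D_s(x;h)-\tilde f(h)\qquad(x+h\in B_q).
\end{equation}
Granting this, put $\Lambda v=Tz+T'(v-x)$ and $\ell=\tilde f+s'(x)-\xi T'$. Then \eqref{eq:claim} says that $\|\Lambda\cdot\|+\ell-s$ attains its maximum on $B_q$ at $x$. We have $s'(x)\to s'(z)$ coordinatewise, and hence in $\ell_1$ by dominated convergence. Thus $\ell=\theta+\eps\xi T+o(1)$. Both $\ell$ and $\Lambda-T$ are therefore $O(\eps)$ on $B_q$, which proves (V).

\medskip
\emph{Step 4: proof of \eqref{eq:claim}.}
Suppose first that $\|h\|_\lambda\ge\rho_1$, and let $h_0=x+h-z$. Up to $o(1)$ as $\delta\to0$ and $L\to\infty$, the two sides of \eqref{eq:claim} are $D((1-\eps)Th_0)\le D(Th_0)$ and $D_s(z;h_0)-f(h_0)$. So \eqref{eq:claim} follows from the term $\gamma\|h_0\|_\lambda^2\ge\gamma\rho_1^2/4$ in \eqref{eq:contact}.

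Now let $\|h\|_\lambda\le\rho_1$. Write $h=k+Uc$ with $P_Ly+k\in B_{c_0}$ and $\tilde b+c\in B_G$. Then $\vartheta:=-\ip{\tilde b}{c}\ge|c|^2/2$. If $k_J$ is the restriction of $k$ to $J\cap[1,L]$, then
$$
\Sigma:=|M_xh|^2-\tilde f(h)=|M_xh|^2+(-f(k_J))+\delta\|k_J\|_\lambda+\tilde\beta\vartheta
$$
is a sum of four non-negative terms. By (T2), it suffices to prove $D(T'h)\le\Sigma$. Since $\tilde f(h)=O(\rho_1)$, the numbers $\vartheta$, $|c|$ and $\|k\|_\lambda$ are $o(1)$.

Let $c^\perp$ be the projection of $c$ onto $b^\perp$, and put
$$
(k',c')=(P_Lk,c^\perp)+BZh,\qquad h'=k'+U(c'-r(c')b).
$$
The vector $k'$ equals $k_J$ on $J$ and is $o(1)$ on the finite set $I$. Hence $z+h'\in\widetilde B$ and $\|h'\|_\lambda\le\rho$. Moreover $T'h=(1-\eps)T(h'+g_1+g_2)$, where $g_1=P_LUc-Uc^\perp$ and $g_2=r(c')Ub$.

Let $W=|\Xi(k',c')|^2\ge\frac\beta2|c'|^2$. We have $|c-c^\perp|\le\vartheta+|b-\tilde b||c|$ and $\|U-P_LU\|\to0$, so
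$$
\|g_1\|_\lambda^2=o(1)\vartheta,\qquad\|g_2\|_\lambda^2=o(1)W .
$$
Note that $M(P_Lk+Uc^\perp)+Zh=M_xh-Mg_1$. For $L$ large, we also have $2|Zh||Mk_J|\le\delta\|k_J\|_\lambda$. Therefore \eqref{eq:proj} gives
$$
W\le\tfrac\beta2|c^\perp|^2+|M_xh-Mg_1|^2+\delta\|k_J\|_\lambda,
\quad\text{so}\quad W-f(k_J)\le(1+o(1))\Sigma .
$$
Next, $-f(h')=-f(k_J)+\beta r(c')$ and $r(c')=(1+o(1))|c'|^2/2$. Thus \eqref{eq:local}, used at the point $z^\delta$, gives
$$
D(Th')\le(1+\eps+o(1))W-f(k_J)\le(1+\eps+o(1))\Sigma .
$$
Finally, \eqref{eq:absorb} yields $D(T'h)\le(1-\eps^2+o(1))\Sigma\le\Sigma$.
\end{proof}

\begin{theorem}\label{thm:martin}
Let $q$ be a smoothing of $\|\cdot\|_\infty$, and let $\sum s_m$ be a series of tame seminorms converging uniformly on $B_q$. Then $(c_0,q+\sum s_m)$ has property \textup{(D)}. In particular, for every Banach space $F$,
$$
\overline{\NA(\X,F)\cap\Fin(\X,F)}=\K(\X,F).
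$$
\end{theorem}

\begin{proof}
The partial sums are tame, so Proposition~\ref{prop:smooth} and Lemma~\ref{lem:V} apply. The norm of $\X$ has this form by (M1)--(M3) and Proposition~\ref{prop:tame}.
\end{proof}

This answers the question left open in \cite[Subsection~6.3]{HMR}: no finite-dimensional space fails property B because of operators defined on $\X$.

\section{Compact seminorms}\label{sec:compact}

In this section we show that smallness cannot replace the structural assumptions of Theorems~\ref{thm:finite} and~\ref{thm:martin}. The seminorm is built so that remote coordinates can always change a certain Hessian by a fixed amount while hardly changing its trace.

\begin{lemma}\label{lem:bumps}
Let $\eta,\delta\in(0,1)$. There is $n\in\N$ such that, for every $\gamma>0$, there are $v_1,\dots,v_n\in C_c^\infty(\R^2)$ with the following properties.
\begin{enumerate}
\item[\rm(a)] $\|\nabla^2v_i\|\le1$, $|\operatorname{tr}\nabla^2v_i|\le\eta$ and $|v_i|+|\nabla v_i|\le\gamma$ everywhere.
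\item[\rm(b)] For each $|\xi|\le\frac12$, some $v_i$ is supported within distance $\delta$ of $\xi$ and satisfies $\nabla^2v_i(\xi)=\operatorname{diag}(\frac12,-\frac12)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. The Hessian of $v(\xi)=\frac14(\xi_1^2-\xi_2^2)\chi(\alpha\log|\xi|)$ is $\chi(\alpha\log|\xi|)\operatorname{diag}(\frac12,-\frac12)+O(\alpha)$. For small $\alpha>0$, the function $v$ therefore satisfies the first two bounds in (a). It is supported in the open unit disc, and it is quadratic on the disc of radius $1/m$ for some $m\in\N$.

Partition the unit disc into finitely many cells of diameter at most $\delta/4$. Group the points $\xi'$ of $(\varrho/m)\mathbb Z^2$ in the disc by their cell and their class modulo $2\varrho\mathbb Z^2$. For each group, add up the disjointly supported functions $\varrho^2v((\cdot-\xi')/\varrho)$. The number of groups, counting empty ones, does not depend on $\varrho$. Both (a) and (b) hold when $\varrho$ is small.
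\end{proof}

\begin{theorem}\label{thm:counter}
Let $q$ be the supremum norm or a smoothing of it, and let $(\lambda_n)$ be any positive sequence. There is a continuous seminorm $s(x)\le\sum\lambda_n|x_n|$ on $c_0$ such that $\NA((c_0,q+s),\ell_2^3)$ is not dense in $\Lin(c_0,\ell_2^3)$.
\end{theorem}

\begin{proof}
Write $B_q=B_{c_0}+K$ with $K$ compact. Let $c=1/100$ and $R=2\sup_{B_q}\|\cdot\|_\infty$. Choose three coordinates on which all elements of $K$ are bounded by $c/10$, and accordingly write $x=(x_0,e,t)\in\R\times\R^2\times c_0$. Let $\Omega$ be the set of pairs $(e,t)$ of supremum norm at most $R$.

\medskip
\emph{Step 1: the seminorm.}
We construct functions $v_{j,i}$, $1\le i\le n_j$, by induction on $j$. For $r=(r_j)_j$ with $r_j$ in the unit ball of $\ell_1^{n_j}$, write $u_j^r=\sum_{l\le j}\sum_ir_{l,i}v_{l,i}$.

At stage $j$, choose $\delta_j\in(0,\frac18)$ so that all Hessians $\nabla^2u_{j-1}^r$ vary by at most $1/j$ over distances up to $\delta_j$. Let $n_j$ be given by Lemma~\ref{lem:bumps} for $\eta=c2^{-j}$ and $\delta=\delta_j$. Let $t_j$ be the block formed by the next $2^{n_j}$ coordinates of $t$, and let $\iota_j:\ell_1^{n_j}\to\ell_\infty^{2^{n_j}}$ be a linear isometry. Choose $\mu_j>0$ below all the $\lambda_n$ belonging to this block, with
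$$
\mu_j\le\delta_j^2/j,\qquad\mu_j\le\mu_{j-1}/j,\qquad(2+R)\mu_j\le10^{-6}2^{-j},
$$
where $\mu_0=1$. Finally, take the $v_{j,i}$ from Lemma~\ref{lem:bumps} with $\gamma=\mu_j/j$. Note that $\eps_j:=\sum_{l>j}\mu_l$ is both $o(\mu_j)$ and $o(\delta_{j+1}^2)$.

Let $\mathcal A$ be the compact convex set of those $r$ with $\|\nabla^2u_j^r\|\le1$ everywhere for all $j$. Put $u^r=\lim_ju_j^r$, and define
\begin{gather*}
S(\xi,t)=\tfrac12|\xi|^2+\max_{r\in\mathcal A}\Bigl[u^r(\xi)-\sum_j\mu_j\|\iota_jr_j-t_j\|_\infty\Bigr],\\
\sigma(e,t)=\max_{\xi\in\R^2}\,[\ip{\xi}{e}-S(\xi,t)].
\end{gather*}
The function $S$ is convex in $\xi$ and concave in $t$. Hence $\sigma$ is jointly convex, and $S(\xi,t)=\max_e[\ip{\xi}{e}-\sigma(e,t)]$. Since $S-\frac12|\xi|^2$ is $10^{-6}$-Lipschitz in $\xi$, any pair $(e,\xi)$ realizing these maxima has $|e-\xi|\le10^{-6}$. Also $|\sigma-\frac12|e|^2|\le10^{-6}$ on $\Omega$, and $\sigma$ is $1$-Lipschitz in $t$ for the norm $\sum\mu_j\|t_j\|_\infty$.

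Let $s_0(x)$ be the supremum of $|(a+\alpha)x_0+\ip{\xi}{e}+\tau(t)|$ over the affine functions $\alpha+\ip{\xi}{e}+\tau(t)$ that support $\sigma$ at points of $\Omega$. For a large constant $a$,
$$
s_0(1,e,t)=a+\sigma(e,t)\ \text{ on }\Omega,\qquad s_0(x)\le C\Bigl(|x_0|+|e|+\sum\mu_j\|t_j\|_\infty\Bigr).
$$
For small $\kappa>0$, put $s=(1+c)\kappa^2s_0$, which has the required bound, and $Tx=(x_0,\kappa e)\in\ell_2^3$. Suppose that an operator $T'$ with $\|T'-T\|\le\kappa^3$ attains its norm $m$ for $q+s$ at a point $x$ with $q(x)=1$. We derive a contradiction.

\medskip
\emph{Step 2: a second-difference inequality.}
On $B_q$ we have $|T'y|=|y_0|+O(\kappa)$. After a change of sign, $m$ and $x_0$ thus lie within $c/5$ of $1$. Write $x/x_0=(1,\bar e,\bar t)$. Let $|e|\le\frac12$, and let $\zeta$ be supported far enough out, with $\|\zeta\|_\infty\le\frac14$. Then $x_0(1,e,\bar t+\zeta)\in B_q$, as one sees by changing only the summand of $x$ in $B_{c_0}$. Consequently
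\begin{equation}\label{eq:star}
|T'(1,e,\bar t+\zeta)|-|T'(1,\bar e,\bar t)|\le m(1+c)\kappa^2\bigl(\sigma(e,\bar t+\zeta)-\sigma(\bar e,\bar t)\bigr).
\end{equation}
On $\Omega$ we have $|T'(1,e,t)|=1+\frac12\kappa^2|e|^2+O(\kappa^3)$, and $m(1+c)\ge1+c/2$. Taking $e=0$ and $\zeta=0$ therefore gives $|\bar e|\le\frac18$.

Put $h=e-\bar e$, $w_0=T'(1,\bar e,\bar t)$ and $w=T'(0,h,\zeta)$. Let $w^\perp$ be the component of $w$ orthogonal to $w_0$. The left-hand side of \eqref{eq:star} equals $\ip{w_0}{w}/|w_0|+|w^\perp|^2/(2+O(\kappa))$. For $\zeta=0$, the map $h\mapsto w^\perp$ is a bijection onto $w_0^\perp$ that multiplies lengths by $\kappa(1+O(\kappa))$. So there are $\bar\xi\in\R^2$ and linear maps $\ell,A$ with
$$
\sigma(\bar e+h,\bar t+\zeta)\ge\sigma(\bar e,\bar t)+\ip{\bar\xi}{h}+\ell(\zeta)+\frac{|h+A\zeta|^2}{2(1+2c)} .
$$
In particular, $\bar\xi$ is a subgradient of $\sigma(\cdot,\bar t)$ at $\bar e$, so $|\bar\xi|\le\frac14$. For $|\eta|\le\frac18$, the maximum over $e$ giving $S(\bar\xi+\eta,\bar t+\zeta)$ is attained in $|e|\le\frac12$. Hence
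$$
S(\bar\xi+\eta,\bar t+\zeta)\le S(\bar\xi,\bar t)+\ip{\eta}{\bar e-A\zeta}-\ell(\zeta)+\tfrac{1+2c}2|\eta|^2 .
$$
Adding three instances of this inequality, we obtain
\begin{multline}\label{eq:second}
S(\bar\xi+\eta,\bar t+\zeta)+S(\bar\xi-\eta,\bar t+\zeta)+2S(\bar\xi,\bar t-\zeta)-4S(\bar\xi,\bar t)\\
\le(1+2c)|\eta|^2 .
\end{multline}

\medskip
\emph{Step 3: the contradiction.}
Let $r\in\mathcal A$ realize $S(\bar\xi,\bar t)$, and let $r^{[j]}=(r_1,\dots,r_j,0,\dots)\in\mathcal A$. Comparing $r$ with $r^{[j-1]}$ gives $\|\iota_jr_j-\bar t_j\|_\infty\le\|\bar t_j\|_\infty+o(1)$ as $j\to\infty$. Since $\bar t\in c_0$, it follows that $\|r_j\|_1\to0$.

Call $b\in\ell_1^{n_j}$ \emph{admissible} if $\|b\|_1\le\frac14$ and $r^{[j]}\pm b\in\mathcal A$, where $b$ is placed in the $j$th block. For such a $b$, put $u=u_j^r+\sum_ib_iv_{j,i}$, and use \eqref{eq:second} with $\zeta=\iota_jb$. Bound its first two terms below by testing with $r^{[j]}+b$, and the third by testing with $r^{[j]}-b$. The penalties in the first $j$ blocks cancel, which leaves
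$$
u(\bar\xi+\eta)+u(\bar\xi-\eta)-2u(\bar\xi)\le2c|\eta|^2+8\eps_j .
$$
Taking $|\eta|=\delta_{j+1}$, we conclude that
\begin{equation}\label{eq:eig}
\text{both eigenvalues of }\nabla^2u(\bar\xi)\text{ are at most }2c+o(1).
\end{equation}

The vector $b=0$ is admissible, and $|\operatorname{tr}\nabla^2u_j^r|\le c$. Therefore $\|\nabla^2u_j^r(\bar\xi)\|\le3c+o(1)$. Apply this with $j-1$, and use the choice of $\delta_j$ and $\|r_j\|_1\to0$. We find that $\|\nabla^2u_j^r\|\le\frac12$ within distance $\delta_j$ of $\bar\xi$, for large $j$.

Choose $v_{j,i}$ as in Lemma~\ref{lem:bumps}(b) for the point $\bar\xi$. Then one quarter of the $i$th unit vector is admissible. The corresponding Hessian $\nabla^2u(\bar\xi)$ has an eigenvalue at least $\frac18-3c-o(1)$. This contradicts \eqref{eq:eig}, because $5c<\frac18$.
\end{proof}

This seminorm is the uniform limit, on the unit ball, of the finite-rank seminorms $s\circ P_L$. So in Theorem~\ref{thm:finite} series of finite-rank seminorms cannot be replaced by their limits, however fast the convergence.

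\begin{thebibliography}{99}
\bibitem{AK} F.~Albiac and N.~J.~Kalton, \emph{Topics in Banach space theory}, 2nd ed., Springer, 2016.
\bibitem{BP} E.~Bishop and R.~R.~Phelps, \emph{A proof that every Banach space is subreflexive}, Bull. Amer. Math. Soc. 67 (1961), 97--98.
\bibitem{DGS} G.~Debs, G.~Godefroy and J.~Saint-Raymond, \emph{Topological properties of the set of norm-attaining linear functionals}, Canad. J. Math. 47 (1995), 318--329.
\bibitem{Fig} A.~Figalli, \emph{The Monge--Amp\`ere equation and its applications}, European Mathematical Society, 2017.
\bibitem{HMR} M.~Han, M.~Mart\'in and D.~L.~Rodr\'iguez-Vidanes, \emph{Norm-attaining operators on renormings of $c_0$}, arXiv preprint, November 2026.
\bibitem{JW} J.~Johnson and J.~Wolfe, \emph{Norm attaining operators}, Studia Math. 65 (1979), 7--19.
\bibitem{KLM} V.~Kadets, G.~L\'opez-P\'erez and M.~Mart\'in, \emph{Some geometric properties of Read's space}, J. Funct. Anal. 274 (2018); arXiv:1704.00791.
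\bibitem{KLMW1} V.~Kadets, G.~L\'opez-P\'erez, M.~Mart\'in and D.~Werner, \emph{Equivalent norms with an extremely nonlineable set of norm attaining functionals}, J. Inst. Math. Jussieu 19 (2020); arXiv:1709.01756.
\bibitem{KLMW2} V.~Kadets, G.~L\'opez-P\'erez, M.~Mart\'in and D.~Werner, \emph{Norm attaining operators of finite rank}, in: The mathematical legacy of Victor Lomonosov, De Gruyter, 2020; arXiv:1905.08272.
\bibitem{LM} K.~de Leeuw and H.~Mirkil, \emph{A priori estimates for differential operators in $L_\infty$ norm}, Illinois J. Math. 8 (1964), 112--124.
\bibitem{Lin} J.~Lindenstrauss, \emph{On operators which attain their norm}, Israel J. Math. 1 (1963), 139--148.
\bibitem{MarC} M.~Mart\'in, \emph{Norm-attaining compact operators}, J. Funct. Anal. 267 (2014); arXiv:1306.1155.
\bibitem{Mar} M.~Mart\'in, \emph{A Banach space whose set of norm-attaining functionals is algebraically trivial}, J. Funct. Anal. 288 (2025); arXiv:2406.07273.
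\bibitem{Read} C.~J.~Read, \emph{Banach spaces with no proximinal subspaces of codimension 2}, Israel J. Math. 223 (2018), 493--504.
\bibitem{Rmo} M.~Rmoutil, \emph{Norm-attaining functionals need not contain 2-dimensional subspaces}, J. Funct. Anal. 272 (2017); arXiv:1503.06112.
\end{thebibliography}

\end{document}
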